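\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\mm}{\mathfrak{m}}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\title[Finite resolutions of supersingular representations]{Finite resolutions of supersingular representations and the case of $\mathrm{GL}_n(\mathbf{Q}_p)$}
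\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a $p$-adic reductive group of semisimple rank $r$. We prove that a supersingular mod $p$ representation of $G$ which has a resolution by finitely generated compact inductions has Gelfand--Kirillov dimension at most $r$. It follows that for $n\geq 3$, the representation of $\GL_n(\Qp)$ attached by patching to an irreducible Galois representation has no such resolution. For $n\geq 4$, neither does any supersingular representation with a generic Serre weight. The proof shows that the derived smooth dual of a compact induction differs from a compact induction only by parabolically induced representations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

This paper concerns the finiteness properties of the representations that occur in the mod $p$ Langlands program. Breuil showed in \cite{Br} that a supersingular representation of $\GL_2(\Qp)$ is the cokernel of a Hecke operator on a compact induction, and Colmez built his functor on finite presentations of this kind in \cite{Co}. For the other local fields $F$, the supersingular representations of $\GL_2(F)$ are not finitely presented. This is due to Hu \cite{Hu} in characteristic $p$, to Schraen \cite{Sc} for quadratic extensions of $\Qp$, and to Wu \cite{Wu} for all proper extensions. These results leave open whether the good behaviour of $\GL_2(\Qp)$ persists for $\GL_n(\Qp)$. The question matters for the categorical conjectures of \cite{EGHe}, which are formulated with finitely presented representations. We show that, as far as resolutions are concerned, it does not persist.

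We first fix some notation. The coefficient field is $k=\overline{\mathbf{F}}_p$, and all representations are smooth. Let $G$ be the group of $\Qp$-points of a connected reductive group over $\Qp$, let $Z$ be its centre, and let $r\geq 1$ be its semisimple $\Qp$-rank. We write $\ind$ for compact induction, and $\Ind_P^G$ for induction from a parabolic subgroup $P=MN$. An irreducible admissible representation is \emph{supersingular} if it is not a subquotient of any $\Ind_P^G\sigma$ with $P\neq G$ and $\sigma$ an irreducible admissible representation of $M$. By \cite{He,AHHV}, this agrees with the definition by Hecke eigenvalues. The Gelfand--Kirillov dimension of an admissible representation $\pi$ is written $\delta(\pi)$.

A representation $\pi$ with central character $\zeta$ is \emph{of type $\FP_m$} if there is an exact sequence
\[ E_m\to\cdots\to E_1\to E_0\to\pi\to 0 \]
in which each $E_i$ is a finite direct sum of representations $\ind_{JZ}^G\tau$. Here $J$ is a compact open subgroup, and $\tau$ is finite dimensional with $Z$ acting by $\zeta$. Thus $\FP_1$ means finitely presented.

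\begin{thA}
Let $\pi$ be an admissible representation of $G$ with a central character. If $\pi$ is of type $\FP_r$, then it has a subrepresentation $\pi'$ with no supersingular subquotient such that $\delta(\pi/\pi')\leq r$. In particular, every supersingular subquotient of $\pi$ has dimension at most $r$.
\end{thA}

The bound is attained by the supersingular representations of $\GL_2(\Qp)^r$. The representations of arithmetic interest are expected to have the dimension of the flag variety. For $\GL_n(\Qp)$ this is $n(n-1)/2$, whereas $r=n-1$.

A Serre weight of $\GL_n(\Fp)$, of highest weight $(a_1,\ldots,a_n)$, will be called \emph{$m$-generic} if $a_i-a_j$ is at distance at least $m$ from $(p-1)\mathbf{Z}$ for all $i\neq j$. For fixed $n$, the proportion of Serre weights that are $p^{3/4}$-generic tends to $1$ as $p\to\infty$.

\begin{thB}
If $n\geq 4$, a supersingular representation of $\GL_n(\Qp)$ which contains a $p^{3/4}$-generic Serre weight is not of type $\FP_{n-1}$. Nor is it a subquotient of an admissible representation of type $\FP_{n-1}$.
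\end{thB}

If $p\nmid 2n$ and $\rho:\mathrm{Gal}(\overline{\mathbf{Q}}_p/\Qp)\to\GL_n(k)$ is irreducible, the patching construction of \cite{CEG} gives an admissible representation $\Pi(\rho)$ of $\GL_n(\Qp)$. It is the candidate for the mod $p$ Langlands correspondent of $\rho$.

\begin{thC}
If $n\geq 3$, $p\nmid 2n$ and $\rho$ is irreducible, then $\Pi(\rho)$ is not of type $\FP_{n-1}$.
\end{thC}

Two points are not settled here. We do not know whether $\GL_n(\Qp)$, for $n\geq 3$, has supersingular representations of dimension at most $n-1$. Theorem A shows that only these could be of type $\FP_{n-1}$. Also, our method says nothing about type $\FP_m$ for $m<r$, and so nothing about finite presentation alone when $r\geq 2$.

The proof of Theorem A compares two duals of $\pi$. The first is the derived smooth dual of Kohlhaase \cite{Ko} and Schneider--Sorensen \cite{SS1}, whose cohomology reaches degree $\delta(\pi)$. The second is computed by compactly supported cochains on the building, and lies in degrees at most $r$. We show that they agree up to parabolically induced representations. For complex representations, the analogous comparison is familiar from Schneider--Stuhler \cite{SSt} and Bezrukavnikov--Kazhdan \cite{BK}. In characteristic $p$, the closest earlier work is that of Schneider and Sorensen \cite{SS2}. They determine the degrees in which the derived functors of smooth induction vanish, and apply this to smooth duals. What we need, and prove, is the structure of these derived functors as representations of $G$.

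Chapter 1 collects the homological tools. Chapter 2 studies the dual of a compact induction, by spreading it out as a sheaf on a compactification in the style of Guivarc'h and R\'emy \cite{GR}. Chapter 3 proves Theorem A and then applies it to $\GL_n(\Qp)$.

\section{Background and preliminaries}

In this chapter and the next, $G$ is semisimple. We work in the derived category $D^+(G)$ of smooth representations. A complex is called \emph{admissible} if its cohomology groups are admissible and almost all zero.

\subsection{Admissible representations and smooth duality}

Let $U$ be a uniform open subgroup of $G$ and let $\Lambda=k[[U]]$, a noetherian Auslander regular ring. A representation $V$ is admissible if and only if its linear dual $V^\vee$ is finitely generated over $\Lambda$. Admissible representations are therefore artinian, and they are stable under subquotients and extensions. By definition,
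\[ \delta(V)=\dim G-\min\{i:\Ext^i_\Lambda(V^\vee,\Lambda)\neq 0\}. \]
The dimension of an extension is the larger of the dimensions of its two terms. The space of invariants of $U^{p^j}$ in $V$ has dimension $O(p^{j\delta(V)})$ as $j\to\infty$ (see \cite[\S 2]{EP}).

Choose an injective resolution $\mathcal{I}$ of the trivial representation. For a bounded complex $V$, let $S(V)$ be the complex of smooth vectors in $\Hom_k^\bullet(V,\mathcal{I})$. Its terms are injective, and for bounded $A$ and $B$ we have
\begin{equation}\label{adj}
\Hom(A,S(B))=\Hom(A\otimes B,k)=\Hom(B,S(A))
\end{equation}
in $D^+(G)$ (see \cite{SS1}). If $V$ is a representation, the cohomology of $S(V)$ is
\[ S^i(V)=\varinjlim_U\Ext^i_U(V,k), \]
where $U$ runs through the compact open subgroups.

We use the following result of Kohlhaase \cite[\S 3]{Ko}. It comes from the identification of $S^i(V)^\vee$ with $\Ext_\Lambda^{\dim G-i}(V^\vee,\Lambda)$ and from the Auslander condition.

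\begin{prop}\label{kohl}
If $V$ is admissible, then $S^i(V)$ is admissible and $\delta(S^i(V))\leq i$.
\end{prop}

\begin{lemm}\label{upper}
Let $\pi$ be an admissible representation, $B$ a bounded complex in degrees at most $r$, and $a:\pi\to S(B)$ a morphism. The image of $H^0(a)$ has dimension at most $r$.
\end{lemm}

\begin{proof}
By \eqref{adj}, $a$ corresponds to a morphism $B\to S(\pi)$. This factors through the truncation $T=\tau_{\leq r}S(\pi)$, so that $a$ factors as $\pi\to S(T)\to S(B)$. The representation $H^0(S(T))$ has a finite filtration whose graded pieces are subquotients of the $S^i(S^i(\pi))$ for $0\leq i\leq r$. By Proposition \ref{kohl}, it is admissible of dimension at most $r$.
\end{proof}

\subsection{Parabolic induction and its right adjoint}

Let $P=MN$ be a proper parabolic subgroup. The functor $\Ind_P^G$ is exact and commutes with direct sums. It therefore has a right adjoint which preserves injectives, and the derived functor $R_P:D^+(G)\to D^+(M)$ is again right adjoint to $\Ind_P^G$.

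\begin{lemm}\label{noss}
If $\sigma$ is an admissible representation of $M$, then $\Ind_P^G\sigma$ has no supersingular subquotient.
\end{lemm}

\begin{proof}
Since $\sigma$ is artinian, it has a well ordered, continuous, exhaustive filtration with irreducible admissible graded pieces $\sigma_i$. An irreducible subquotient of $\Ind_P^G\sigma$ is then a subquotient of some $\Ind_P^G\sigma_i$.
\end{proof}

This lemma holds for reductive $G$ as well. The next proposition belongs to Emerton's theory of derived ordinary parts \cite{Em}, and the comparison of compact and parabolic induction in its proof is that of \cite{HMS}. We give the short argument.

\begin{prop}\label{radm}
If $V$ is an admissible complex, then so is $R_PV$.
\end{prop}

\begin{proof}
Choose a torsion-free pro-$p$ open subgroup $K$ with an Iwahori factorization $K=\overline{N}_0M_0N_0$. Choose $z$ in the centre of $M$ such that the groups $N_b=z^bN_0z^{-b}$ increase to $N$ and the groups $\overline{N}_a=z^a\overline{N}_0z^{-a}$ decrease to $1$. For $a\geq b\geq 0$, put
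\[ H_{a,b}=z^aKz^{-a}\cap z^bKz^{-b}=\overline{N}_aM_0N_b. \]
The spaces $C_c(G/H_{a,b})$ form a direct system, by pullback when $a$ increases and by summation over fibres when $b$ increases. These operations commute, because $H_{a,b}H_{a+1,b+1}=H_{a,b+1}$ and $H_{a,b}\cap H_{a+1,b+1}=H_{a+1,b}$ for $a>b$.

The limit over $a$ is $C_c^\infty(G/M_0N_b)$. The map $G/M_0N_b\to G/M_0N$ is locally trivial with fibre $N/N_b$, so the further limit over $b$ is
\[ C_c^\infty(G/M_0N)=\Ind_P^G(\ind_{M_0}^M1). \]
The pairs $(a,a)$ are cofinal, so this representation is the limit of a sequence of copies of $\ind_K^G1$. Since $H^i(K,V)$ is finite dimensional, the Milnor exact sequence gives
\[ \dim H^i(M_0,R_PV)\leq\dim H^i(K,V). \]
The right side vanishes for almost all $i$. A minimal injective resolution of $R_PV$ over the pro-$p$ group $M_0$ has $\dim H^i(M_0,R_PV)$ copies of $C^\infty(M_0,k)$ in degree $i$. Hence $R_PV$ is admissible.
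\end{proof}

\begin{defi}
An object $Y$ of $D^+(G)$ is \emph{parabolic} if there are morphisms $0=Y_0\to Y_1\to\cdots\to Y_t=Y$ whose cones are shifts of representations $\Ind_P^G\sigma$. Here $P\neq G$, and $\sigma$ is any smooth representation of $M$.
\end{defi}

Parabolic objects are stable under shifts and cones. Lemma \ref{noss} fails when $\sigma$ is not admissible, so the cohomology of a parabolic object may have supersingular subquotients. We get around this by the method of ghost maps (see \cite{Ch}).

\begin{prop}\label{ghost}
Let $\pi$ be an admissible representation, $Y$ a parabolic object and $f:Y\to\pi$ a morphism. There is a morphism $g:\pi\to V$ in $D^+(G)$ such that $gf=0$ and the kernel of $H^0(g)$ has no supersingular subquotient.
\end{prop}

\begin{proof}
Put $V_0=\pi$, and define $V_{i+1}$ by the distinguished triangle
\[ \bigoplus_P\Ind_P^GR_PV_i\to V_i\to V_{i+1}, \]
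where $P$ runs through the proper standard parabolic subgroups. All the $V_i$ and $R_PV_i$ are admissible by Proposition \ref{radm}. By Lemma \ref{noss}, the kernel of $H^0(V_i)\to H^0(V_{i+1})$ has no supersingular subquotient. The same then holds for the kernel of $\pi\to H^0(V_t)$.

By adjunction, a morphism from a shift of $\Ind_P^G\sigma$ to $V_i$ becomes zero in $V_{i+1}$. Suppose that the composite $Y_i\to Y\to V_i$ is zero. Then $Y_{i+1}\to V_i$ factors through the cone of $Y_i\to Y_{i+1}$, so that $Y_{i+1}\to V_{i+1}$ is zero. By induction, we may take $V=V_t$.
\end{proof}

\subsection{Coefficient systems on the building}

Let $X$ be the Bruhat--Tits building of $G$. It is a contractible, locally finite cell complex of dimension $r$. The group $G$ acts on it with compact open stabilizers and finitely many orbits of cells.

Let $\pi$ be an admissible representation. For each vertex $x$, choose a decreasing sequence of open normal subgroups $U_x^{(e)}$ of the stabilizer of $x$, with trivial intersection, in such a way that $U_{gx}^{(e)}=gU_x^{(e)}g^{-1}$. For a cell $F$, let $\mathcal{V}_F^{(e)}\subset\pi$ be the space of vectors fixed by $U_x^{(e)}$ for every vertex $x$ of $F$. These finite dimensional spaces form an equivariant coefficient system, as in \cite{SSt}. Let $C^{(e)}$ be its complex of oriented chains, placed in degrees $-r,\ldots,0$, and let $\varepsilon:C^{(e)}\to\pi$ be the augmentation.

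\begin{prop}\label{retract}
If $\pi$ is of type $\FP_r$, then for some $e$ there is a morphism $s:\pi\to C^{(e)}$ in $D^+(G)$ such that $\varepsilon s$ is the identity.
\end{prop}

\begin{proof}
The union of the $C^{(e)}$ is the chain complex of $X$ with constant coefficients $\pi$, which is a resolution of $\pi$. It has no nonzero cycle in degree $-r$. Hence $H^{-r}(C^{(e)})=0$ for all $e$.

Let $E$ be the complex $E_r\to\cdots\to E_0$ given by the hypothesis. The functors $\Ext^i_G(\ind_J^G\tau,-)=H^i(J,\tau^*\otimes -)$ commute with direct limits. So $\Hom(E,-)$ commutes with direct limits of uniformly bounded complexes, and $E\to\pi$ lifts to a morphism $E\to C^{(e)}$ for some $e$.

There is a distinguished triangle $H^{-r}(E)[r]\to E\to\pi$, and
\[ \Hom(H^{-r}(E)[r],C^{(e)})=\Hom_G(H^{-r}(E),H^{-r}(C^{(e)}))=0. \]
The lift therefore factors through a morphism $s:\pi\to C^{(e)}$. The endomorphism $\varepsilon s$ of $\pi$ is the identity on $H^0$, hence it is the identity.
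\end{proof}

\section{Study of the dual of a compact induction}

Fix a compact open subgroup $J$ of $G$ and a finite dimensional representation $\tau$ of $J$. The natural pairing of $\ind_J^G\tau$ with $\ind_J^G\tau^*$ gives a morphism
\[ \iota:\ind_J^G\tau\to S(\ind_J^G\tau^*). \]
Our aim in this chapter is to show that its cone is parabolic.

\subsection{Limits of lattices}

Let $\g$ be the Lie algebra of $G$. We define $\exp$ by its power series in a faithful representation. Choose a $J$-stable lattice $\jj\subset\g$ with $[\jj,\jj]\subset p^2\jj$. We take it so small that $J_0=\exp\jj$ is a uniform open normal subgroup of $J$ acting trivially on $\tau$. Put $U_e=\exp(p^e\jj)$ for $e\geq 0$. For $y=gJ\in G/J$, write $J_y$, $J_{0,y}$, $\jj_y$ and $\tau_y$ for the conjugates of $J$, $J_0$, $\jj$ and $\tau$ by $g$.

The closed subgroups of $\g$ form a metrizable profinite space for the Chabauty topology, on which $G$ acts continuously. The subgroups that meet a given compact open subset of $\g$ form a compact open subset of this space. Let $\mathcal{Y}$ be the closure of $\{\jj_y:y\in G/J\}$. For $L\in\mathcal{Y}$, let $\uu(L)$ be the largest $\Qp$-subspace contained in $L$. Let $\mathcal{Y}_d$ be the set of $L$ with $\dim\uu(L)=d$.

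\begin{lemm}\label{strata}
\leavevmode
\begin{enumerate}
\item For each $L\in\mathcal{Y}$, the space $\uu(L)$ is the Lie algebra of the unipotent radical of a parabolic subgroup.
\item The set $\mathcal{Y}_0$ is discrete, and $y\mapsto\jj_y$ maps $G/J$ onto it with finite fibres.
\item The union $\mathcal{Y}_0\cup\cdots\cup\mathcal{Y}_d$ is open. The map $\uu$ is continuous from $\mathcal{Y}_d$ to a finite disjoint union of spaces $G/P$, where $P\neq G$ if $d>0$.
\end{enumerate}
\end{lemm}

\begin{proof}
Suppose that $\jj_{y_i}\to L$. By the Cartan decomposition, $y_i=a_is_ib_iJ$, where the $a_i$ and $b_i$ lie in a fixed compact set, and the $s_i$ lie in a maximal split torus and satisfy $|\alpha(s_i)|\geq 1$ for all simple roots $\alpha$. After passing to a subsequence, we may assume that $a_i\to a$, and that each $|\alpha(s_i)|$ is bounded or tends to infinity.

Let $P=MN$ be the standard parabolic subgroup whose Levi factor has for simple roots those with $|\alpha(s_i)|$ bounded. Then $\Ad(s_i)^{-1}$ tends to $0$ on $\nn=\mathrm{Lie}\,N$, and $\Ad(s_i)$ is bounded on the Lie algebra of the opposite parabolic subgroup. The lattices $\Ad(b_i)\jj$ lie between two fixed lattices. So $\Ad(a)^{-1}L$ contains $\nn$ and is bounded modulo $\nn$. Hence $\uu(L)=\Ad(a)\nn$, which proves (1).

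If $\uu(L)=0$, then $P=G$. The $s_i$ are then bounded, since $G$ is semisimple, and so $(y_i)$ has a constant subsequence. This proves (2).

Finally, if $L_i\to L$, then any limit in a Grassmannian of subspaces of the $L_i$ is contained in $L$. So $\dim\uu$ is upper semicontinuous, and $\uu$ is continuous on $\mathcal{Y}_d$. As the normalizer of $\nn$ is $P$, this proves (3).
\end{proof}

\subsection{The action of unipotent radicals}

Fix $i\geq 0$ and put $R^i=S^i(\ind_J^G\tau^*)$. The Mackey decomposition and Shapiro's lemma give
\begin{equation}\label{mackey}
R^i=\varinjlim_U\ \prod_{y\in U\backslash G/J}H^i(U\cap J_y,\tau_y).
\end{equation}
An element of level $U$ is thus a $U$-invariant family $c=(c_y)_{y\in G/J}$ with $c_y\in H^i(U\cap J_y,\tau_y)$. The transition maps are restrictions, and $G$ acts by conjugation. Since $U_e\cap J_y$ is torsion-free, $R^i=0$ for $i>\dim G$.

If $f\in C^\infty(\mathcal{Y},k)$, the function $y\mapsto f(\jj_y)$ is invariant under an open subgroup of $G$. The formula $(fc)_y=f(\jj_y)c_y$ therefore makes $R^i$ a module over $C^\infty(\mathcal{Y},k)$, compatibly with the action of $G$. In other words, $R^i$ is the space of sections of a $G$-equivariant sheaf on $\mathcal{Y}$.

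The Hochschild--Serre spectral sequence of the normal subgroup $U\cap J_{0,y}$ of $U\cap J_y$ defines a filtration of length $i+1$ on $H^i(U\cap J_y,\tau_y)$. This filtration is compatible with restriction and conjugation. We obtain a filtration
\[ R^i=\Fil^0R^i\supset\cdots\supset\Fil^{i+1}R^i=0 \]
by $G$-stable $C^\infty(\mathcal{Y},k)$-submodules.

\begin{prop}\label{unip}
Let $L\in\mathcal{Y}$, $n\in\exp\uu(L)$ and $c\in\gr^aR^i$. The germ of $nc-c$ at $L$ is zero.
\end{prop}

\begin{proof}
Lift $c$ to an element of $\Fil^aR^i$ of some level $U_e$, and write $n=\exp A$. As $A$ is nilpotent, it has conjugates arbitrarily close to $0$, so that $\exp$ is defined and continuous near $A$. Choose $b$ such that $\exp(A+p^b\jj)\subset nU_e$. The set $W$ of those $L'\in\mathcal{Y}$ that meet $A+p^b\jj$ is a compact open neighbourhood of $L$. Choose $e'>e$ such that $U_{e'}$ stabilizes $W$ and
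\[ \Ad(n')^{-1}(p^{e'}\jj)\subset p^{e+1}\jj\qquad\text{for all }n'\in nU_e. \]
Both $c$ and $nc$ can be viewed at level $U_{e'}$. It is enough to show that their components at $y$ agree modulo $\Fil^{a+1}$ whenever $\jj_y\in W$.

Fix such a $y$. By the definition of $W$, there is an element $n'\in J_{0,y}\cap nU_e$, and we have $n'c=nc$. Put
\[ H=U_e\cap J_y,\quad H_0=U_e\cap J_{0,y},\quad H'=U_{e'}\cap J_y,\quad H_0'=U_{e'}\cap J_{0,y}. \]
The element $n'$ fixes $y$ and acts trivially on $\tau_y$. So the two components are the pullbacks of $c_y\in H^i(H,\tau_y)$ by the two homomorphisms
\[ H'\to H,\qquad h\mapsto h\quad\text{and}\quad h\mapsto n'^{-1}hn'. \]
Both send $H_0'$ into $H_0$. They induce the same map $H'/H_0'\to H/H_0$, because $n'$ lies in the normal subgroup $J_{0,y}$ of $J_y$.

We have $H_0=\exp\hh$, where $\hh=p^e\jj\cap\jj_y$ satisfies $[\hh,\hh]\subset p^2\hh$. So $H_0$ is uniform, and by Lazard's theorem \cite[V.2.2]{La}, $H^*(H_0,k)$ is the exterior algebra on $\Hom(\hh/p\hh,k)$. If $\xi\in p^{e'}\jj\cap\jj_y$, then
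\[ \Ad(n')^{-1}\xi-\xi\in p^{e+1}\jj\cap p\jj_y=p\hh. \]
Here membership in $p^{e+1}\jj$ follows from the choice of $e'$, and membership in $p\jj_y$ from the fact that $n'\in\exp\jj_y$. The two homomorphisms therefore induce the same map $H^*(H_0,\tau_y)\to H^*(H_0',\tau_y)$.

They thus agree on the $E_2$ terms of the Hochschild--Serre spectral sequences, and hence on the graded pieces of the abutments.
\end{proof}

\subsection{The cone of $\iota$}

We now put the two preceding paragraphs together.

\begin{theo}\label{cone}
The cone of $\iota:\ind_J^G\tau\to S(\ind_J^G\tau^*)$ is parabolic.
\end{theo}

\begin{proof}
We use the formalism of sheaves on totally disconnected spaces from \cite[\S\S 1.13--1.16 and 2.23]{BZ}. Let $V$ be the space of sections of an equivariant sheaf on $\mathcal{Y}$. For a locally closed subset $\mathcal{Y}'$, write $V(\mathcal{Y}')$ for the space of compactly supported sections on $\mathcal{Y}'$. This is an exact functor of $V$. By Lemma \ref{strata}, $V$ has a finite $G$-stable filtration with graded pieces $V(\mathcal{Y}_d)$, whose first step is $V(\mathcal{Y}_0)$.

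By part (2) of that lemma, $R^i(\mathcal{Y}_0)$ consists of the families in \eqref{mackey} with finite support. For $i=0$, these form the subrepresentation $\ind_J^G\tau$, embedded by $H^0(\iota)$. For $i>0$ they are zero, since a cohomology class of positive degree vanishes on a small enough open subgroup. The cone of $\iota$ is therefore bounded, and its cohomology groups are the $R^i/R^i(\mathcal{Y}_0)$. These have finite filtrations with graded pieces $V(\mathcal{Y}_d)$, where $V=\gr^aR^i$ and $d>0$.

By part (3) of the lemma, $V(\mathcal{Y}_d)$ is a finite direct sum of representations $\Ind_P^G\sigma$, where $P=MN$ is a proper parabolic subgroup and $\sigma$ is the representation of $P$ on $V(\uu^{-1}(\mathrm{Lie}\,N))$. Every element of $\sigma$ is the restriction of a global section. So $N$ acts trivially on $\sigma$ by Proposition \ref{unip}, and $\sigma$ is a representation of $M$.
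\end{proof}

\section{Finite resolutions and dimension}

We first prove the main result. We then show that two families of representations of $\GL_n(\Qp)$ are too large to satisfy its conclusion.

\subsection{Proof of the dimension bound}

The group $G$ is now reductive again.

\begin{theo}\label{main}
If $\pi$ is admissible, has a central character and is of type $\FP_r$, then it has a subrepresentation $\pi'$ with no supersingular subquotient such that $\delta(\pi/\pi')\leq r$.
\end{theo}

\begin{proof}
Suppose first that $G$ is semisimple. Let $C=C^{(e)}$ and $s:\pi\to C$ be given by Proposition \ref{retract}. Let $B$ be the complex of finitely supported oriented cochains on $X$ with coefficients in the duals of the $\mathcal{V}_F^{(e)}$. It lies in degrees $0,\ldots,r$.

The pairing $C\otimes B\to k$ gives a map of complexes $\iota:C\to S(B)$, compatible with the filtrations by the dimension of the cells. On the graded pieces, it is a finite direct sum of shifts of maps of the kind studied in Chapter 2. By Theorem \ref{cone}, there is a distinguished triangle
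\[ Y\to C\xrightarrow{\ \iota\ }S(B) \]
in which $Y$ is parabolic.

Apply Proposition \ref{ghost} to the composite $Y\to C\to\pi$, and let $g:\pi\to V$ be the morphism that it provides. Since $g\varepsilon$ vanishes on $Y$, we have $g\varepsilon=h\iota$ for some $h:S(B)\to V$. Hence
\[ g=g\varepsilon s=h\circ\iota s. \]
Let $\pi'$ be the kernel of $H^0(\iota s)$. It is contained in the kernel of $H^0(g)$, so it has no supersingular subquotient. Lemma \ref{upper}, applied to $\iota s:\pi\to S(B)$, gives $\delta(\pi/\pi')\leq r$.

In general, let $G'$ be the group of points of the derived group. Then $G'Z$ is open, normal and of finite index in $G$. The restriction of $\pi$ to $G'$ is admissible of type $\FP_r$, and restriction preserves the dimension of the subquotients of $\pi$. Let $\pi'$ be the largest $G'$-subrepresentation of $\pi$ with no supersingular subquotient for $G'$. It is stable under $G$, and $\delta(\pi/\pi')\leq r$ by the semisimple case.

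It remains to check that an irreducible $G$-subquotient $\pi_0$ of $\pi'$ is not supersingular. Its restriction to $G'$ is semisimple of finite length. Let $\pi_1$ be one of its constituents. Then $\pi_1$ is a subquotient of some $\Ind_{P\cap G'}^{G'}\sigma$, with $P\neq G$ and $\sigma$ an irreducible admissible representation of $M'=M\cap G'$. Extend $\sigma$ to $M'Z$ by the central character of $\pi$. Now $\pi_0$ embeds in the induction of $\pi_1$ from $G'Z$ to $G$, so it is a subquotient of $\Ind_P^G(\ind_{M'Z}^M\sigma)$. As $M'Z$ has finite index in $M$, Lemma \ref{noss} shows that $\pi_0$ is not supersingular.
\end{proof}

\subsection{Representations with a generic Serre weight}

From now on, $G=\GL_n(\Qp)$. Let $K_j=1+p^j\mathrm{M}_n(\Zp)$, and let $T$ be the diagonal torus. We view $T(\Fp)$ as a subgroup of $T(\Zp)$ by Teichm\"uller lifts.

\begin{prop}\label{lower}
Let $\pi$ be an admissible representation of $G$ containing an $m$-generic Serre weight, where $m\geq 1$. Then
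\[ \delta(\pi)\geq\lfloor n^2/4\rfloor\,\frac{\log(m+1)}{\log p}. \]
\end{prop}

\begin{proof}
For a chamber $D$ of the standard apartment, let $I_D$ be its pro-$p$ Iwahori subgroup. Let $D_*$ be the standard chamber. The Serre weight contains a nonzero vector $v$ which is fixed by $I_{D_*}$, and on which $T(\Fp)$ acts by the character $\chi$ with exponents $(a_1,\ldots,a_n)$.

Put $b=\lfloor n/2\rfloor$, and let $z=\mathrm{diag}(p,\ldots,p,1,\ldots,1)$ with $b$ entries equal to $p$. Let $N$ be the abelian unipotent radical of the standard parabolic subgroup of type $(b,n-b)$. Fix $j\geq 1$ and a minimal gallery
\[ D_0=z^jD_*,\ D_1,\ \ldots,\ D_\ell=D_*. \]
Its length is $\ell=jb(n-b)=j\lfloor n^2/4\rfloor$. The wall between $D_{i-1}$ and $D_i$ belongs to a root $\alpha_i$ of $N$. There is an elementary matrix $u_i\in N(\Zp)$ which generates $I_{D_i}$ modulo its normal subgroup $I_{D_{i-1}}\cap I_{D_i}$, of index $p$. The operators $x_i=u_i-1$ on $\pi$ commute and are locally nilpotent.

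Put $w_0=z^jv$. Inductively, let $m_i$ be the largest integer such that $x_i^{m_i}w_{i-1}\neq 0$, and put $w_i=x_i^{m_i}w_{i-1}$. We claim that $m_i\geq m$, that $w_i$ is fixed by $I_{D_i}$, and that $T(\Fp)$ acts on $w_i$ by a Weyl conjugate of $\chi$.

The last two assertions hold for $w_0$. Assume them for $w_{i-1}$. The parahoric subgroup of the common face of $D_{i-1}$ and $D_i$ has pro-$p$ radical $I_{D_{i-1}}\cap I_{D_i}$, with quotient $\GL_2(\Fp)\times(\Fp^\times)^{n-2}$. Under this quotient, $w_{i-1}$ generates a quotient $Q$ of a principal series. The two constituents of that principal series are twists of $\mathrm{Sym}^c$ and $\mathrm{Sym}^{p-1-c}$, where $c$ is congruent modulo $p-1$ to the difference of two of the exponents of $\chi$. Both $c$ and $p-1-c$ are therefore at least $m$.

In an irreducible quotient of $Q$, the image of $w_{i-1}$ is a lowest weight vector with respect to $\alpha_i$, so it generates that quotient over $k[x_i]$. Hence $m_i\geq m$. The vector $w_i\in Q$ is fixed by $u_i$, and so by $I_{D_i}$. It spans the socle of the $T(\Fp)$-stable module $k[x_i]w_{i-1}$, so it is an eigenvector of $T(\Fp)$. Its character is the highest weight of a constituent of $Q$. This is the character of $w_{i-1}$ or its image under the reflection in $\alpha_i$, and the claim follows.

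We next show that the vectors $x^fw_0=x_1^{f_1}\cdots x_\ell^{f_\ell}w_0$, for $0\leq f_i\leq m_i$, are linearly independent. Given a nontrivial relation, let $f$ be the lexicographically smallest exponent occurring in it, and multiply the relation by $\prod_ix_i^{m_i-f_i}$. This sends $x^fw_0$ to $w_\ell\neq 0$. If $f'>f$ first differs from $f$ at the index $i$, then $x^{f'}w_0$ is sent to a multiple of $x_i^{m_i+1}w_{i-1}=0$. This is a contradiction.

The vector $w_0$ is fixed by $z^jK_1z^{-j}\supset K_{j+1}$, and $N(\Zp)$ normalizes $K_{j+1}$. So all the $x^fw_0$ are fixed by $K_{j+1}$, and
\[ \dim\pi^{K_{j+1}}\geq(m+1)^{j\lfloor n^2/4\rfloor}. \]
The left side is $O(p^{j\delta(\pi)})$, which gives the proposition.
\end{proof}

\begin{theo}\label{generic}
Let $\pi$ be a supersingular representation of $\GL_n(\Qp)$ containing an $m$-generic Serre weight, where $m\geq 1$ and $(m+1)^{\lfloor n^2/4\rfloor}>p^{n-1}$. Then $\pi$ is not a subquotient of an admissible representation of type $\FP_{n-1}$.
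\end{theo}

\begin{proof}
Proposition \ref{lower} gives $\delta(\pi)>n-1$, and we apply Theorem \ref{main}.
\end{proof}

For $n\geq 4$ we have $n-1\leq\frac34\lfloor n^2/4\rfloor$. We may therefore take $m=p^{3/4}$, which proves Theorem B.

\subsection{Representations attached to Galois representations}

Suppose that $p\nmid 2n$, and let $\rho$ be an irreducible $n$-dimensional representation of $\mathrm{Gal}(\overline{\mathbf{Q}}_p/\Qp)$ over $k$. It is defined over the residue field of a finite extension of $\Qp$, whose ring of integers we denote by $\mathcal{O}$, with uniformizer $\varpi$. Since $\rho$ is induced from a character, it has a potentially diagonalizable lift of regular weight, and the construction of \cite[\S 2]{CEG} applies.

Put $K=\GL_n(\Zp)$. The construction provides a power series ring $S_\infty$ in $s$ variables over $\mathcal{O}$, a complete local noetherian $S_\infty$-algebra $(R_\infty,\mm)$, and a nonzero $R_\infty[G]$-module $M_\infty$ which is finitely generated and projective over $S_\infty[[K]]$. The ring $R_\infty/\varpi$ has dimension $s+n(n+1)/2$ (see \cite{BIP} for the dimension of the local deformation ring).

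The representation $\Pi(\rho)$ is obtained from the Pontryagin dual of $M_\infty/\mm M_\infty$ by extending scalars to $k$. It is admissible and has a central character \cite[\S 4]{CEG}. It may depend on the choices made in the construction, and what follows holds for all of them. The next proposition is known.

\begin{prop}\label{patched}
We have $\delta(\Pi(\rho))\geq n(n-1)/2$, and every irreducible subrepresentation of $\Pi(\rho)$ is supersingular.
\end{prop}

\begin{proof}
The module $M_\infty/\varpi$ has dimension $s+n^2$ over $(S_\infty/\varpi)[[K]]$. By the dimension theory of Gee and Newton \cite[Appendix A]{GN}, dividing by an element of $\mm$ lowers the dimension by at most one. The quotient of $M_\infty/\varpi$ by a system of parameters of $R_\infty/\varpi$ thus has dimension at least $n(n-1)/2$. This quotient is killed by a power of $\mm$, so it has a finite filtration by quotients of $M_\infty/\mm M_\infty$. The first assertion follows.

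Suppose that $\Pi(\rho)$ has an irreducible subrepresentation which is not supersingular. By \cite{He}, there is a Serre weight $\sigma$ such that one of the Hecke operators $T_i$, with $1\leq i\leq n-1$, has a nonzero eigenvalue on $\Hom_K(\sigma,\Pi(\rho))$. Write $\sigma$ as a quotient of a lattice $W$ in the algebraic representation with the same highest weight.

The patched module $M_\infty(W)$ is $\mathcal{O}$-torsion free and supported on crystalline lifts of $\rho$. The Hecke operators act on it through the coefficients of the characteristic polynomial of the crystalline Frobenius \cite[\S 4]{CEG}. So the normalized lift of $T_i$ is a unit at some point of the support in characteristic zero. The Newton and Hodge polygons of the corresponding lift of $\rho$ then meet at abscissa $i$, and this lift is reducible (see \cite[\S\S 4.4--4.5]{EGH}). This contradicts the irreducibility of $\rho$.
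\end{proof}

\begin{theo}
If $n\geq 3$, then $\Pi(\rho)$ is not of type $\FP_{n-1}$.
\end{theo}

\begin{proof}
Suppose that it is, and let $\pi'\subset\Pi(\rho)$ be given by Theorem \ref{main}. If $\pi'$ were nonzero, it would have an irreducible subrepresentation, which would be supersingular by Proposition \ref{patched}. So $\pi'=0$, and
\[ n(n-1)/2\leq\delta(\Pi(\rho))\leq n-1. \]
This forces $n\leq 2$.
\end{proof}

\end{document}
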